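\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\VV}{\mathbb V}
\newcommand{\TOP}{\mathrm{TOP}}
\newcommand{\STOP}{\mathrm{STOP}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GC}{\mathrm{GC}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\map}{\mathrm{map}}
\newcommand{\Bt}{\mathsf{Bt}}
\newcommand{\Ba}{\mathsf{Ba}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\piq}{\pi^{\QQ}}
\DeclareMathOperator*{\colim}{colim}
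\DeclareMathOperator*{\holim}{holim}

\begin{document}
\title{Rational characteristic classes of euclidean bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the rational homotopy type of $B\STOP(d)$, and with it the ring of rational characteristic classes of oriented bundles with fiber $\RR^d$, for every $d\ge 6$. The space is rationally a product of $B\STOP$, a space whose Quillen model is Kontsevich's Lie algebra of graphs and, for odd $d$, a factor coming from the algebraic $K$-theory of $\ZZ$. For even $d$ we obtain a closed formula for the ring with the Euler class inverted.
\end{abstract}
\maketitle

\section{Introduction}
The rational characteristic classes of oriented vector bundles of rank $d$ are the polynomials in the Pontryagin classes $p_i$ and, for even $d$, the Euler class $e$. The relations are $p_i=0$ for $2i>d$ and $p_{d/2}=e^2$. These classes are also defined for bundles whose structure group is $\STOP(d)$, the orientation preserving part of the group $\TOP(d)$ of homeomorphisms of $\RR^d$. Reis and Weiss \cite{ReisWeiss} examined the hypothesis that the relations persist, and translated it into the orthogonal calculus of the functor $\Bt(V)=B\TOP(V)$. The hypothesis turned out to be false \cite{Dalian}, and in fact the $p_i$ satisfy no relations \cite{GRWind}. This leaves the question behind it: what is the ring $H^*(B\STOP(d);\QQ)$? The answer is known in degrees up to about $3d$ for even $d$ \cite{KRWdisc} and about $5d/2$ for odd $d$ \cite{KrRW}. We give it in all degrees.

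Let $\GC^2_d$ be Kontsevich's differential graded Lie algebra, over $\QQ$, of connected graphs with all valences at least $2$; see \cite{Kontsevich,Willwacher}. Tadpoles, that is, edges with equal ends, are allowed. A graph with $E$ edges and loop order (first Betti number) $\ell$ has homological degree $d\ell-E$. The differential splits vertices and the bracket inserts one graph into another. Let $\fg_d$ be the subalgebra spanned by the graphs without tadpoles whose valences are at least $3$, together with, for even $d$, the graph $L$ having one vertex and one edge. It has finite type and lives in degrees $\ge d-1$. Write $B\fg_d$ for the simply connected rational space with Quillen model $\fg_d$.

\begin{thmA}
For $d\ge 6$ there is a rational homotopy equivalence
\[
B\STOP(d)\simeq_\QQ
\begin{cases}
B\STOP\times B\fg_d & d\text{ even},\\
B\STOP\times B\fg_d\times\prod_{i\ge1}K(\QQ,d+4i+1) & d\text{ odd},
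\end{cases}
\]
whose first coordinate is stabilization and whose second coordinate comes from the action of $\TOP(d)$ on the little $d$-disks operad. Hence, as a ring,
\[
H^*(B\STOP(d);\QQ)\cong \QQ[p_1,p_2,\dots]\otimes H^*_{\mathrm{CE}}(\fg_d)\otimes\QQ[k_1,k_2,\dots],
\]
where $H^*_{\mathrm{CE}}$ is Chevalley--Eilenberg cohomology and the generators $k_i$, of degree $d+4i+1$, are present for odd $d$ only.
\end{thmA}

The theorem determines the rational $k$-invariants and Whitehead products as well as the homotopy groups. They are far from trivial: for even $d$ the homology of $\fg_d$ contains a free Lie algebra on infinitely many generators \cite{Willwacher,Brown}. The cohomology of $\fg_d$ is a finite calculation in each degree, but no closed formula for it is known. There is one after inverting the Euler class.

\begin{corB}
For even $d\ge6$,
\[
H^*(B\STOP(d);\QQ)[e^{-1}]\cong\QQ[e^{\pm1},p_1,p_2,\dots]\otimes\Lambda[w_1,w_2,\dots],\qquad |w_i|=-(4i+1).
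\]
\end{corB}

A description of $B\TOP(d)$ through the first Taylor approximation of $\Bt$ and the automorphisms of the rationalized little disks operad was proposed by Randal-Williams \cite{ICM}. Those automorphisms were computed by Fresse, Turchin and Willwacher \cite{FTW,FW}. Disk bundles have been constructed from certain graphs by Watanabe and Botvinnik--Watanabe \cite{Watanabe,BotWat}. We follow Weiss \cite{Dalian} and \cite{KRWdisc,KrRW} in approaching disks through manifolds and handlebodies of large genus. We model their framed moduli spaces by configuration space integrals, and return to genus zero by multiple disjunction. Our integrals are local in two of the $d$ directions. This makes them strictly compatible with changes of genus. It also lets us transplant them to $S^2\times\RR^{d-2}$, where they can be compared with the operad. The results on which we rely are stated where they are used; \cite{FTW,FW,KK,LF} are cited as preprints. We prove nothing about $d=4,5$.

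\smallskip
\emph{Organisation.} Section~\ref{s-easy} reduces theorem~A to a counting statement and a detection statement. Sections~\ref{s-graphs}, \ref{s-moduli} and~\ref{s-int} set up graphs, moduli spaces and integrals. Counting is done in section~\ref{s-descent} and detection in section~\ref{s-smooth}. Section~\ref{s-euler} proves corollary~B.

\section{Easy reductions}\label{s-easy}
Throughout $d\ge6$, and $\piq_j$ means $\pi_j\otimes\QQ$.

The first derivative of $\Bt$ is Waldhausen's $A(*)$. Its rational homotopy is $\QQ$ in degrees $0,5,9,\dots$, and $\Or(1)$ acts trivially in degree $0$ and by sign otherwise; see \cite{Waldhausen} and \cite[\S3]{ReisWeiss}. So the homotopy fiber of $T_1\Bt(\RR^d)\to B\TOP$ is rationally $K(\QQ,d)$ for even $d$, and $\prod_{i\ge1}K(\QQ,d+4i+1)$ for odd $d$. All rational homotopy groups of $T_1\Bt(\RR^d)$ lie in even degrees. Its universal cover is therefore rationally the product of this fiber with $B\STOP$. We also recall that $B\Or(d)\to B\TOP(d)$ is rationally $(d+2)$-connected \cite[Essay V]{KS}.

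Let $\mathsf E_d$ be the little disks operad and $\Ba_d$ the classifying space of the derived automorphisms of its rationalization $\mathsf E_d^\QQ$. There is a map $a\colon B\TOP(d)\to\Ba_d$; see \cite{BW,KKfound}. By \cite{FTW,FW} the automorphisms of $\mathsf E_d^\QQ$ are equivalent, as a simplicial monoid, to $\QQ^\times\ltimes\exp_\bullet(\GC^2_d)$. Here $\exp_\bullet$ is the simplicial group integrating a complete Lie algebra. The factor $\QQ^\times$ records the degree on $\mathsf E_d(2)\simeq S^{d-1}$, and acts with weight equal to the loop order. The homology of $\GC^2_d$ is that of $\fg_d$ plus classes of polygons, which have loop order one and degree $<d-1$ \cite[Prop.~3.4]{Willwacher}. Thus $B\fg_d$ is the $(d-1)$-connected cover of $\Ba_d$.

\begin{prop}[Counting]\label{p-count}
For $j\ge d+3$,
\[ \dim\piq_jB\TOP(d)=\dim\piq_jT_1\Bt(\RR^d)+\dim H_{j-1}(\fg_d). \]
\end{prop}

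\begin{prop}[Detection]\label{p-detect}
For $j\ge d+3$ the homomorphism
\[ \piq_jB\TOP(d)\longrightarrow\piq_jT_1\Bt(\RR^d)\oplus\pi_j\Ba_d \]
is injective.
\end{prop}

\begin{proof}[Proof of theorem A from the propositions]
The loop order one quotient of $\GC^2_d$ is abelian. It provides twisted cohomology classes on $\Ba_d$ which detect $\pi_j\Ba_d$ for $2\le j<d$. Their pullbacks to $B\TOP(d)$ have coefficients twisted by the orientation character. They vanish, because $B\Or(d)$ has no such cohomology below degree $d$. Hence $a$ lifts to a map $B\STOP(d)\to B\fg_d$. Combine this with the map to $B\STOP$ if $d$ is even, and with the map to the universal cover of $T_1\Bt(\RR^d)$ if $d$ is odd.

On $\piq_j$ with $j\ge d+3$ the result is an isomorphism by the two propositions. For $j\le d+2$ the group $\piq_jB\SO(d)$ maps onto $\piq_jB\STOP(d)$, so it suffices that it maps isomorphically to the target. This holds because in these degrees $B\fg_d$ contributes only one copy of $\QQ$, for $j=d$ even, which is detected by the Euler class of the fibration with fiber $\mathsf E_d^\QQ(2)$.
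\end{proof}

\section{Graphs}\label{s-graphs}
Fix $n\ge3$. We treat an \emph{even case} $d=2n$ and an \emph{odd case} $d=2n+1$ in parallel, with real coefficients.

In the even case let $H=H_g$ be $\RR^{2g}$, placed in degree $n$, with the hyperbolic $(-1)^n$-symmetric form. Let $\mathbf G_g$ be its isometry group and $c\in H\otimes H$ the copairing. In the odd case let $H=H'\oplus H''$, where $H'=\RR^g$ has degree $n$ and its dual $H''$ has degree $n+1$. Let $\mathbf G_g=\GL_g$ and let $c\in H''\otimes H'$ be the copairing.

We consider finite graphs, with tadpoles and multiple edges allowed, whose vertices may carry \emph{hairs} labelled multilinearly by $H$. A \emph{flag} is a half-edge or a hair. In the even case a graph is \emph{admissible} if every vertex has at least three flags. In the odd case the edges are directed, and the \emph{outgoing} flags are the tails of edges and the hairs labelled in $H''$. A graph is then admissible if every vertex either has at least three flags, at least one of them outgoing, or has exactly two flags, both outgoing.

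Give edges the cohomological degree $d-1$ and vertices the degree $-d$. Let $\cA_g$ be the span of the admissible graphs modulo isomorphism, with Koszul signs. Under disjoint union it is the free graded commutative algebra on the connected graphs. It has a differential $\delta_0+\delta_1$. The operator $\delta_0$ contracts an edge which is not a tadpole. The operator $\delta_1$ cuts an edge into two hairs and labels them by $c$. Let $Q_g$ be the complex of indecomposables, spanned by the connected graphs.

Assign weights to flags as follows. A hair weighs its degree. A half-edge weighs $n-\frac12$ in the even case; in the odd case a tail weighs $n+1$ and a head $n-1$. Since $n\ge3$, every half-edge weighs at most $d-3$, and
\begin{equation}\label{e-weight}
\text{a vertex with $m$ flags has total weight at least } d+m/3 .
\end{equation}
So a graph of degree $k$ has at most $3k$ flags, and $\cA_g$ is a connected Sullivan algebra of finite type.

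For any $d$ let $\mathsf G_d$ be the complex of connected graphs without hairs, with valences at least $3$, differential $\delta_0$, and sign $(-1)^d$ for reversing an edge. Put $h^k_d=\dim H^k(\mathsf G_d)$. Tadpoles do not affect this cohomology \cite[Prop.~3.4]{Willwacher}, so $h^k_d=\dim H_{k+d}(\fg_d)$ for $k\ge0$. In the even case $Q_0=\mathsf G_d$.

A \emph{tensor representation} is $R=H^{\otimes J}$ in the even case, and $R=H'^{\otimes J'}\otimes H''^{\otimes J''}$ with $J=J'\sqcup J''$ in the odd case. Call a partition of $J$ \emph{admissible} if each block has at least two elements and, in the odd case, meets $J''$. A block determines an admissible graph with one vertex and no edges, except when it consists of two dual factors; in that case it determines their pairing. So an admissible partition determines an equivariant map $R\to\cA_g$.

\begin{lem}\label{l-inv}
In any fixed degree and for large $g$, the admissible partitions give a basis for the cohomology of $\Hom_{\mathbf G_g}(R,\cA_g)$.
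\end{lem}

\begin{proof}
Compare \cite{FNW}. By the fundamental theorems of invariant theory, the complex is spanned by graphs in which some hairs are matched with elements of $J$, the other hairs are joined in pairs by \emph{dashed} edges, and the other elements of $J$ are paired. The only relations come from isomorphisms. The operator $\delta_1$ makes an ordinary edge dashed. For a fixed underlying graph this is a tensor product of acyclic complexes, one for each edge. Filtering by the number of vertices, we are left with the graphs without edges.
\end{proof}

\begin{lem}\label{l-dies}
In the even case the projection $Q_g\to Q_0$ is zero on $H^k$, for $g$ large compared with $k$.
\end{lem}

\begin{proof}
It suffices to consider invariant cocycles. The invariants of $Q_g$ are spanned by graphs with a set of dashed edges whose removal leaves the graph connected. For a fixed underlying graph of loop order $\ell$, these sets are the independent sets of a matroid of rank $\ell$, and $\delta_1$ is the coboundary of the augmented independence complex. That complex is shellable \cite{Bjorner}. So $\delta_1$ has cohomology only where there are $\ell$ dashed edges.

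Let $x=x_0+\dots+x_\ell$ be a cocycle of loop order $\ell$, where $x_s$ has $s$ dashed edges and hence $v+s$ vertices for some fixed $v$. Its image in $Q_0$ is $x_0$. By \cite[Thm.~1.1]{Willwacher}, the even graph complex has no cohomology with $v\le\ell$ vertices, so we may assume $v>\ell$. Then $x_\ell=0$, since there are at most $2\ell-2$ vertices. The last nonzero $x_s$ is therefore $\delta_1$-exact and can be removed by subtracting a coboundary. By descending induction $x$ is a coboundary.
\end{proof}

\begin{lem}\label{l-sink}
In the odd case $\dim H^k(Q_0)=h^k_{2n+1}+h^k_{2n}$.
\end{lem}

A long exact sequence relating such groups is implicit in \cite{Zivkovic}. We need it to split.

\begin{proof}
Two bivalent vertices are never adjacent. Erasing them leaves a graph $\Gamma$ with valences at least $3$, in which the edges that carried a bivalent vertex are undirected and every vertex is the tail of a directed edge. Let $C_1(\Gamma)$ be the space of real functions $t$ on half-edges which take opposite values on the two halves of an edge. Our partial orientations index the cells of the cubical complex
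\[
\Sigma_\Gamma=\{t\in C_1(\Gamma)\mid \text{all }|t_b|\le1,\text{ and each vertex has a half-edge $b$ with }t_b=1\}.
\]
Contraction at a bivalent vertex is the cellular boundary. Contraction of another edge $f$ is induced by the projection $\Sigma_\Gamma\to\Sigma_{\Gamma/f}$. Hence
\[ Q_0=\bigoplus_\Gamma\big(\mathrm{or}_\Gamma\otimes C_*(\Sigma_\Gamma)\big)_{\mathrm{Aut}\,\Gamma}, \]
where $\mathrm{or}_\Gamma$ is the graded line belonging to $\Gamma$ in $\mathsf G_{2n+1}$ and chain degrees count negatively. We may replace $C_*(\Sigma_\Gamma)$ by any quasi-isomorphic functor on the category of graphs, contractions and isomorphisms.

Any $t$ directs those edges on which it is nonzero. Let $\Sigma'\subset C_1(\Gamma)$ be the open set where every vertex is a tail, and $\Sigma''$ the open set where there is a directed cycle. Then
\[ \Sigma_\Gamma\subset\Sigma'\subset\Sigma''\supset H_1(\Gamma;\RR)\smallsetminus0, \]
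naturally in $\Gamma$. We claim that these are homology equivalences. The first two spaces have convex covers with the same nerve, indexed by the choices of a half-edge at each vertex. The complement of $\Sigma'$ is the union of the cones $Z_x=\{t\mid t_b\le0\text{ for all $b$ at }x\}$. The intersection of all the $Z_x$ is $0$. The intersection over a proper nonempty set $A$ of vertices splits off a closed half-line, namely the coordinate of an edge joining $A$ to its complement. So it has no compactly supported cohomology. The same is true after removing $\Sigma''$, since that edge cannot lie on a directed cycle. By Mayer--Vietoris and Alexander duality, $\Sigma'\to\Sigma''$ is a homology equivalence of homology $(\ell-1)$-spheres, $\ell$ being the loop order. Finally orthogonal projection retracts $\Sigma''$ onto $H_1(\Gamma;\RR)\smallsetminus0$. This proves the claim.

Our functor is therefore pulled back from the complex $C_*(\RR^\ell\smallsetminus0)$ of $\GL_\ell(\ZZ)$-modules. The $k$-invariant of that complex is the Euler class of the universal flat bundle, which vanishes with real coefficients by Sullivan's theorem \cite{Sullivan}. So the functor splits into the constant functor and $\det H_1(\Gamma)$ in chain degree $\ell-1$. The first summand gives $\mathsf G_{2n+1}$. Twisting by $\det H_1$ turns an odd orientation into an ordering of the edges, and lowering the degree by $\ell-1$ then gives $\mathsf G_{2n}$.
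\end{proof}

\section{Framed moduli spaces}\label{s-moduli}
Let $\VV$ be $\RR^{d-2}$ in the even case, and the half-space of $\RR^{d-2}$ with last coordinate $\le0$ in the odd case. Points of $\RR^2\times\VV$ are written $(u,z)$. Put $P=\VV\cap(-1,1)^{d-2}$. Fix a large integer $r$. Choose widely spaced points $u_1,u_2,\ldots\in\RR^2$. For finite $S\subset\NN$ choose bounded open disks $U_S\subset\RR^2$, shaped like combs and increasing with $S$. We ask that $U_S$ contain the disk of radius $2$ about $u_i$ for $i\in S$, and have distance $>3r+2$ from the other $u_i$. Take $U_\emptyset$ to be the unit disk.

Form $M$ from $\RR^2\times\VV$ by making, within distance $\frac12$ of each $(u_i,0)$, a connected sum with $S^n\times S^n$ in the even case and a boundary connected sum with $S^n\times D^{n+1}$ in the odd case. Let $p_0\colon M\to\RR^2\times\VV$ be a smooth map which sends the summands into these balls and is the identity elsewhere. In the odd case let $h$ be minus the last coordinate of $p_0$. We arrange that $h$ is a collar coordinate near $C=\{h\le\varepsilon\}$, where $\varepsilon=1/20$. In the even case put $C=\emptyset$.

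In the odd case embed $M$ in $\RR^d$. Deform the standard framing, within the columns $|u-u_i|<1$, to a framing $\tau$ which near $C$ is a product with last vector $-\partial_h$. This is possible since $S^{2n}$ is $n$-connected. In the even case use the framing induced on the boundary of this manifold.

Put $K_S=p_0^{-1}(U_S\times P)$. A \emph{bundle supported in} an open set $K$ is a smooth $M$-bundle whose structure group consists of diffeomorphisms with compact support in $K$, with a fiberwise framing equal to $\tau$ outside a compact subset of $K$. Diffeomorphisms and framings must be products near $C$. Let $X_S$ be the simplicial set of bundles over simplices supported in $K_S$, all of whose vertices are the trivial bundle. We also write $X_g$ when $|S|=g$, and $X_\infty$ for the union. We identify $H$ with $H^n_c(K_S)$ in the even case, and $H',H''$ with $H^n_c(K_S),H^{n+1}_c(K_S\smallsetminus C)$ in the odd case.

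Let $V_g=\natural^g S^n\times D^{n+1}$ and $\partial V_g=W_g\cup D^{2n}$. Then $X_g$ is a component of the framed moduli space of $W_g$ relative to $\partial W_g$ in the even case, and of $(V_g,W_g)$ relative to $D^{2n}$ in the odd case. There is a homotopy fiber sequence
\begin{equation}\label{e-fib}
F_g\longrightarrow X^{\mathrm{odd}}_g\longrightarrow X_g^{\mathrm{even}},
\end{equation}
where $F_g$ classifies framed $V_g$-bundles trivialized on the whole boundary. The embedding $V_g\subset\RR^d$ provides a left inverse for $F_0\to F_g$ on base point components. By smoothing theory \cite{KS},
\[ \pi_kX_0^{\mathrm{even}}=\pi_{k+2n}\TOP(2n),\qquad \pi_kF_0=\pi_{k+2n+1}\TOP(2n+1), \]
and for $g=0$ the connecting homomorphism of~\eqref{e-fib} is stabilization.

Identify $\NN$ with $\{1,\dots,m\}\times\NN$. For $A\subset\{1,\dots,m\}$ put $A_N=A\times\{1,\dots,N\}$.

\begin{lem}\label{l-cube}
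For every $N$, the map $\Omega X_\emptyset\to\holim_{A\ne\emptyset}\Omega X_{A_N}$ is an isomorphism on $\pi_i$ for $1\le i\le m-d$.
\end{lem}

\begin{proof}
The spaces of framings form a cartesian cube, so it suffices to consider diffeomorphisms. By restriction to the boundary it suffices to consider diffeomorphisms of $W_g$ and of $V_g$ fixing the whole boundary. Up to isotopy, the manifold for $A$ is obtained from the largest one by removing the thickened cocores $D_i$ of the handles with first index $i\notin A$. By isotopy extension, the total fiber of the cube of diffeomorphism groups is the loop space of the total fiber of the cube of spaces of embeddings of $\coprod_{i\notin A}D_i$ in the largest manifold. The cocores have codimension $n\ge3$. So the latter cube is $(3-d+m(n-2))$-cartesian by the multiple disjunction theorem \cite[Thm.~B]{GK}.
\end{proof}

The spaces $H$, $H'$, $H''$ are the lowest nonzero cohomology groups of the fibers, with the indicated supports. Their identity maps therefore extend uniquely to twisted cohomology classes on the universal bundle over $X_g$. Multiplying these and integrating over the fiber, once for each block, we obtain a class in $H^*(X_g;R^\vee)$ from each admissible partition.

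\begin{lem}\label{l-twisted}
These classes form a basis of $\lim_gH^*(X_g;R^\vee)$. In particular $X_\infty$ is rationally acyclic.
\end{lem}

\begin{proof}
We use the method of \cite{KRWtor}. In the odd case put $B^\partial=K(\QQ^{J'},n+2)$ and $B=B^\partial\times K(\QQ^{J''},n+2)$. Let $X_g^B$ be the moduli space in which the fibers also carry a map $(V_g,W_g)\to(B,B^\partial)$, constant on $D^{2n}$. The pair $(B,B^\partial)$ is $1$-connected, $W_g\to B^\partial$ is $n$-connected, and $V_g\cup_{W_g}B^\partial\to B$ is $(n+1)$-connected. Under these conditions and for $n\ge3$, the theorem of Lobo Fernandes \cite[Thm.~B]{LF}, extending \cite{BP}, says that the Pontryagin--Thom map from $X_\infty^B$ to a component of $\Omega^\infty\Sigma^{\infty-d}(B/B^\partial)$ is a homology equivalence. In the even case take $B=K(\QQ^J,n+2)$. The same then holds with $B_+$ in place of $B/B^\partial$, by Galatius and Randal-Williams \cite{GRW1,GRW2}.

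So $H^*(X^B_\infty)$ is freely generated by the fiber integrals of positive degree of monomials in the fundamental classes $\iota_j$, $j\in J$, where in the odd case the monomial must involve $J''$. The degree is positive exactly when there are at least two factors. Hence the part of weight $(1,\dots,1)$ for the action of $(\QQ^\times)^J$ has a basis indexed by the admissible partitions.

The fiber of $X_g^B\to X_g$ is a product over $J$ of Eilenberg--MacLane spaces in degree $1$ or $2$, on the rational forms of $H$, $H'$ or $H''$. The part of weight $(1,\dots,1)$ of its cohomology is $R^\vee$, in a single degree. So that part of $H^*(X^B_g)$ is $H^*(X_g;R^\vee)$, shifted. In the same way $\iota_j$ corresponds to a twisted class on the universal bundle over $X_g$. This restricts to the identity on a fiber, so it is the class used above. The two descriptions of the basis therefore agree.
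\end{proof}

Let $\Gamma_g=\pi_1X_g$, let $G_g$ be its image in $\mathbf G_g(\ZZ)$, and let $T_g$ (or $T_S$) be the fiber of $X_g\to BG_g$. Call a sequence of $\Gamma_g$-modules $A_g$ \emph{bounded} if there is a $b$ such that each $A_g\otimes\RR$ has a filtration of length $\le b$ whose quotients are subquotients of $H^{\otimes q}$ with $q\le b$. Boundedness passes to subquotients, extensions and tensor products.

We shall use Borel's theorem \cite{Borel}. For a subgroup $G$ of finite index in $\mathbf G_g(\ZZ)$ and a summand $A$ of $H^{\otimes q}$,
\begin{equation}\label{e-borel}
H^*(G;A)=\Sym(x_1,x_2,\dots)\otimes A^{\mathbf G_g}
\end{equation}
when $g$ is large compared with $q$ and the degree. Here $\Sym$ is the free graded commutative algebra. The degrees of the $x_i$ are the positive integers congruent to $2n$ mod $4$ in the even case, and $5,9,13,\dots$ in the odd case. Since $H^1$ vanishes, bounded $G$-modules are semisimple for large $g$, and~\eqref{e-borel} holds for them too.

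\begin{lem}\label{l-bounded}
\textup{(i)} $G_g$ has finite index in $\mathbf G_g(\ZZ)$.
\textup{(ii)} $\pi_1T_g$ has a series of bounded length, normal in $\Gamma_g$, whose quotients are finite, or abelian and bounded.
\textup{(iii)} For each $q\ge2$ the modules $\pi_qT_g$ are bounded. Consequently the modules $H_q(T_g;\RR)$ are bounded for all $q$.
\end{lem}

\begin{proof}
The even case is essentially in \cite{KRWalg}, whose argument we follow. The unframed mapping class group has image of finite index in $\mathbf G_g(\ZZ)$. Its subgroup acting trivially on $H_n(W_g)$ maps by the derivative to $H^n(K_S;\pi_n\SO)$, with finite kernel and cokernel. See \cite{Kreck} for the even case, and \cite{Wall,Krannich} for the odd case. The homotopy classes of framings map finite-to-one to $H^n(K_S;\pi_n\SO)$. So that subgroup has finitely many orbits on them, which gives (i). In the odd case a mapping class acting trivially on $H$ acts on $H_n(W_g)$ through the bounded module $\Hom(H_n(V_g),H_{n+1}(V_g,W_g))$. By obstruction theory the homotopy groups of the space of framings are built from finitely many bounded modules. This gives (ii), and reduces (iii) to the conjugation action on the homotopy groups of $\Diff_\partial(N)$ for $N=W_g$ and $N=V_g$.

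Let $\partial_0\subset\partial N$ be the complement of a disk. There is an equivariant homotopy fiber sequence
\[ \Diff_\partial(D^{\dim N})\to\Diff_\partial(N)\to\mathrm{Emb}_{\partial_0}(N,N), \]
with trivial action on the first term. As $N$ is built on $\partial_0$ with handles of codimension $n\ge3$, the embedding tower for the last term converges at a rate independent of $g$ \cite{GW,GK}. Its first stage is a space of bundle maps. Its $k$-th layer is a space of sections over unordered configurations, whose fiber $\Phi_k$ is the total fiber of the cube of configuration spaces of $N$. The rational homotopy groups of the layer are thus built equivariantly from subquotients of $H^*(N^k,\Delta;\piq_*\Phi_k)$, where $\Delta$ consists of the tuples with two equal entries or an entry in $\partial_0$. The modules $H^*(N^k,\Delta)$ are bounded by Mayer--Vietoris. The homotopy groups of the configuration spaces are bounded, since these spaces are iterated fibrations with fibers which are wedges of $N$ and finitely many spheres, and $N$ is a wedge of $n$-spheres. The first stage is treated in the same way.

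It remains to know that the homotopy groups of $\Diff_\partial(D^{\dim N})$ have finite rank. This is proved in \cite{Kupers}, except in dimension $7$. In that dimension suppose (iii) known below degree $q$. By~\eqref{e-fib} and the above, $\piq_qF_0\to\piq_qX_g$ has bounded cokernel, and its kernel is bounded with trivial action, hence of bounded dimension. By~\eqref{e-borel}, the homology groups of $\Gamma_g$ and of the $(q-1)$-st Postnikov stage of $X_g$, with bounded coefficients, have bounded dimension for large $g$. So the kernel of $\piq_qF_0\to H_q(X_g;\QQ)$ has bounded dimension. By lemma~\ref{l-twisted}, $\piq_qF_0$ is the increasing union of these kernels. It is therefore finite dimensional.
\end{proof}

\section{Integrals}\label{s-int}
We adapt Kontsevich's configuration space integrals \cite{Kontsevich}. For fibers with homology compare \cite{CW,Prigge}. Our integrands will have compact support in the interior, so that there are no boundary faces at infinity or on $\partial M$.

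Choose a top degree form $\omega_0$ of integral $1$ on $S^{d-1}$. In the even case it is to be antipodally invariant with support in $|v_d|\ge\frac12$, and in the odd case it is to have support in $v_d\ge\frac12$. Let $\rho(z)=(1+|z|^2)^{1/2}$, and let $\chi\colon\RR\to[0,1]$ be smooth, zero on $(-\infty,\frac12]$ and one on $[1,\infty)$. With $t=\rho(z')-\rho(z)$ put
\[
f(z,z')=\chi(t)\frac{z'}{|z'|}-\chi(-t)\frac{z}{|z|}+\big(1-\chi(t)-\chi(-t)\big)\frac{z'-z}{\rho(z'-z)} .
\]
Then $|f|\le1$, and $\langle f,z'-z\rangle>0$ for $z\ne z'$. For $x=(u,z)$ and $y=(u',z')$, let $\omega^0(x,y)$ be the pullback of $\omega_0$ along the direction of $(u'-u,f(z,z'))$. This is a closed form on the blow-up of the diagonal, with boundary value $\omega_0$, and it is symmetric in the even case. It has three further properties.
\begin{itemize}
\item[(a)] It vanishes unless $|u-u'|\le2$.
\item[(b)] Where $|t|\ge1$, it depends on the point with smaller $\rho$ only through the coordinate $u$ of that point.
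\item[(c)] In the odd case it vanishes near the closure of
\[ Z_h=\{x\ne y\mid h(x)\le\varepsilon,\ h(x)\le h(y)\}. \]
\end{itemize}
To check (c), note that on $Z_h$ the last coordinate of $f$ is $\le0$ if $t\ge-\frac12$. Otherwise it is at most $2\varepsilon$, while $|f|\ge\frac25$.

Let $\mathcal E$ be a bundle over a simplex, supported in $K=K_S$. Let $C_2(\mathcal E)$ be the fiberwise square of its interior, blown up along the diagonal. The framing identifies the new boundary with $\mathcal E\times S^{d-1}$. A \emph{decoration} of $\mathcal E$ consists of the following.
\begin{itemize}
\item[(D1)] A smooth map $p\colon\mathcal E\to\RR^2\times\VV$ taking $K$ into $U_S\times P$, equal to $p_0$ outside a compact subset of $K$. In the odd case it must preserve $h$ near $C$, and preserve the condition $h>\varepsilon$.
\item[(D2)] Closed forms $\alpha_v$ on $\mathcal E$, linear in $v\in H$ and representing $v$ on the fibers, with the corresponding compact supports.
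\item[(D3)] Forms $\omega$ on $C_2(\mathcal E)$ and $\eta$ on the interior of $\mathcal E$, of degree $d-1$, with
\[ d\omega=(\alpha\times\alpha)(c),\qquad \omega|_{\mathcal E\times S^{d-1}}=\omega_0+\eta. \]
In the even case $\omega$ must be symmetric. In the odd case it must vanish near the closure of $Z_h$, which forces $\eta=0$ near $C$.
\end{itemize}
These data are prescribed outside $K$ by a \emph{background}, meaning fixed forms $\alpha,\omega,\eta$ as above on $M$ itself, for all handles at once. Let $K_i$ be the part of the $i$-th column over $P$. In the background, the forms $\alpha_v$ for the $i$-th handle are to be supported in $K_i$. Also $\omega$ is to equal $(p_0\times p_0)^*\omega^0$ outside the sets $O_i$, where $O_i$ is the union of $K_i\times K_i$ and a thin neighborhood of the diagonal of the column. On pairs with just one point in $K$, the background $\omega$ is then pulled back by $p_0\times p_0$ from a form $\bar\omega$. The last condition is:
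\begin{itemize}
\item[(D4)] Near the pairs with no point in $K$, the form $\omega$ is the background form. Near the pairs with just one point in $K$ it is $(p\times p)^*\bar\omega$. The handles outside $S$ carry their background forms $\alpha_v$, and these are included in the formula for $d\omega$.
\end{itemize}

\begin{lem}\label{l-dec}
A background exists, for a suitable sign of $c$. For $k\ge1$, a decoration given over $\partial\Delta^k$ extends over $\Delta^k$.
\end{lem}

\begin{proof}
The map $p$ extends because its targets are contractible. The only obstruction to extending $\alpha_v$ occurs for $k=1$, and it vanishes because the classes at the two ends agree.

Let $Z\subset M\times M$ be the union of the complement of $K\times K$ and, in the odd case, the closure of $Z_h$. All conditions on $\omega$ other than the equation for $d\omega$ can be met using a partition of unity. Two solutions differ by a form whose boundary value is pulled back from $M$ and which vanishes near the closure of the off-diagonal part of $Z$. Since $M\times M$ is obtained from the blow-up by collapsing the boundary spheres, such forms compute $H^*(M\times M,Z)$. We have
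\begin{equation}\label{e-obs}
H^*(M\times M,Z)\cong H^*_c(K\smallsetminus C)\otimes H^*_c(K).
\end{equation}
Indeed, in the odd case the additional region $h(y)<h(x)\le\varepsilon$ is fibered by half-open intervals and contributes nothing. The group~\eqref{e-obs} vanishes below degree $d$. The obstruction to extending $\omega$ over $\Delta^k$ lies in degree $d-k$, so there is none. Symmetry is obtained by averaging.

For the background treat one handle at a time, with $O_i$ in place of $K_i\times K_i$. By the Thom isomorphism for the diagonal, this does not change~\eqref{e-obs} in degrees $\le d$. So we can solve $d\omega=(\alpha\times\alpha)(c')$ for some tensor $c'$. As a current, $d\omega$ is the sum of this form and plus or minus the diagonal. Test it against $\alpha_v\times\alpha_w$, taking $v\in H'$ and $w\in H''$ in the odd case, so that $\omega\wedge(\alpha_v\times\alpha_w)$ has compact support in the interior. This shows that $c'$ is plus or minus the copairing.
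\end{proof}

From now on the simplices of $X_S$ carry decorations, equal to the background at the vertices. By the lemma this does not change the homotopy type. We still have inclusions $X_S\subset X_{S'}$ for $S\subset S'$.

An admissible graph $\Gamma$ determines a form $\omega_\Gamma$ on the fiberwise Fulton--MacPherson configuration space of its vertices in the interior of $\mathcal E$. It is the product of $\alpha_v$ for each hair, $\eta$ for each tadpole and $\omega$ for each other edge. We use $p$ to define $u$ and $\rho$ on $\mathcal E$.

\begin{lem}\label{l-supp}
If $\Gamma$ is connected with at most $r$ edges, then $\omega_\Gamma$ has compact support. On the support, every vertex has $u$-coordinate within distance $3r$ of $U_S$.
\end{lem}

\begin{proof}
If no vertex is in $K$, then $\omega_\Gamma$ is a background form. By~\eqref{e-weight} its degree exceeds the dimension of the fiber, so it is zero. An edge form vanishes unless both ends are in $K$ or their $u$-coordinates are within distance $3$. This proves the second statement.

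Suppose that some vertex has very large $\rho$. By the pigeonhole principle there is a $b>\sup_P\rho$ such that a nonempty set $A$ of vertices has $\rho>b+1$ and the other vertices have $\rho<b$. The edges within $A$ give forms in the positions of $A$ alone. By (b), each term of the form of an edge leaving $A$ has degree at least $d-3$ in the position of its end in $A$. So the degree of $\omega_\Gamma$ in the positions of $A$ is at least the total weight of the flags at $A$. This exceeds $d|A|$, and the form vanishes. (A similar count occurs in \cite{LV}.)

Finally, if some vertex is in $C$, take a vertex with least $h$. It has an outgoing flag, and the corresponding factor is zero.
\end{proof}

Let $I(\Gamma)$ be the fiber integral of $\omega_\Gamma$. For $g=|S|$ let $\cA_S\subset\cA_g$ be the differential subalgebra generated by the connected graphs with at most $r$ edges. It agrees with $\cA_g$ in degrees $\le r/2$. We write $\Omega^*$ for smooth forms on simplicial sets.

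\begin{lem}\label{l-stokes}
$I$ is a map of differential graded algebras $\cA_S\to\Omega^*(T_S)$, and it gives chain maps $\Hom_{\mathbf G_g}(R,\cA_S)\to\Omega^*(X_S;R^\vee)$. These are natural in $S$, where $\cA_{S'}\to\cA_S$ projects the labels.
\end{lem}

\begin{proof}
By lemma~\ref{l-supp}, graphs with a label from a handle outside $S$ give zero over $X_S$. This proves naturality. Multiplicativity is Fubini's theorem. Apply Stokes' theorem. The derivatives of $\omega$ and $\eta$ give $\delta_1$. On the face where a set $A$ of vertices collides, each edge between two vertices of $A$ becomes $\omega_0+\eta$. Expand the product. A term is specified by the subgraph $\gamma$, with vertex set $A$, of the edges for which $\omega_0$ is chosen. Its coefficient is the integral of these forms $\omega_0$ over the configurations of $A$ in $\RR^d$ modulo translation and scaling. For $|A|=2$ this is nonzero only if $\gamma$ is a single edge, and these terms give $\delta_0$.

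Let $|A|\ge3$. If $\gamma$ is disconnected or has a univalent vertex, then the integrand is pulled back from a space of smaller dimension and vanishes. Otherwise $\gamma$ has loop order $\ell\ge1$, and for degree reasons we may assume that it has $d\ell+1$ edges. As $d\ell+1>2(3\ell-3)$, there is a chain of three edges whose two inner vertices are bivalent in $\gamma$. Two of these edges point the same way along the chain. Exchange their difference vectors, moving only the inner vertices. This is an involution of a set of full measure. It multiplies the orientation by $(-1)^d$ and the integrand by $(-1)^{d-1}$, so the integral is zero.
\end{proof}

\section{Descent to the disk}\label{s-descent}
Represent the classes $x_i$ of~\eqref{e-borel} by forms on $B\mathbf G_\infty(\ZZ)$. By lemma~\ref{l-twisted} there are forms $y_i$ on $X_\infty$ with $dy_i=x_i$, unique up to exact forms. They are closed on each $T_S$, and in particular on $T_\emptyset=X_0$. Let $Y$ be the graded vector space with basis $y_1,y_2,\dots$. We obtain maps, natural in $S$,
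\[ \cM_S:=\cA_S\otimes\Sym(Y)\longrightarrow\Omega^*(T_S). \]

\begin{thm}\label{t-disk}
Let $k\ge2$ and let $r$ be large. Evaluation is an isomorphism
\[ \pi_k(X_0)\otimes\RR\longrightarrow\big(H^k(Q_0)\oplus Y^k\big)^\vee . \]
In the even case, the elements annihilated by $Y^k$ map to zero in $\pi_k(X_\infty)\otimes\RR$.
\end{thm}

\begin{proof}
Choose $m$ large compared with $k$ and $d$, and $r$ large compared with $m$. Statements below are meant in a range of degrees which tends to infinity with $r$. In the first three steps fix a nonempty $A\subset\{1,\dots,m\}$, and abbreviate the index $A_N$ to $N$.

\emph{Step 1.} For a tensor representation $R$ consider
\[ \Sym(x_i,y_i\mid dy_i=x_i)\otimes\Hom_{\mathbf G_N}(R,\cA_N)\longrightarrow\Omega^*(X_N;R^\vee). \]
By lemmas~\ref{l-inv} and~\ref{l-twisted} it induces an isomorphism on the inverse limits of the cohomology groups. Filter the source by degree in the $x_i$, and the target by the skeleta of $BG_N$. By~\eqref{e-borel} and lemma~\ref{l-bounded}, the map of $E_2$-terms for large $N$ is the identity of $\Sym(x_i)$ tensored with
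\begin{equation}\label{e-E2}
\Hom_{G_N}(R,H^*(\cM_N))\longrightarrow\Hom_{G_N}(R,H^*(T_N)).
\end{equation}
Here $H^*(\cM_N)\to H^*(T_N)$ is equivariant because the classes $y_i$ are transgressive. All these groups are finite dimensional, so inverse limits are exact. By Zeeman's comparison theorem, \eqref{e-E2} is an isomorphism in the limit.

\emph{Step 2.} We deduce that $H_q(T_N;\RR)\to H^q(\cM_N)^\vee$ is an isomorphism in the colimit. Let $D_N$ be its kernel or its cokernel. These modules are bounded, with constant $b$ say, and semisimple for large $N$. By step~1, $\colim_N(D_N\otimes R)_{G_N}=0$ for every $R$.

Suppose that $\xi\in D_N$ is nonzero in the colimit. For each large $N'$ there is a tensor product $w$ of at most $b$ standard basis vectors such that $\xi\otimes w$ is nonzero in the coinvariants of $G_{N'}$. Now $\xi$ is fixed by the framed mapping classes supported on the boundary connected sum of the new handles. By lemma~\ref{l-bounded}(i), the Zariski closure of their image contains the even permutations of the new handles. So we may assume that $w$ involves only handles in $A_{N+b}$. There are finitely many such $w$, so one of them works for infinitely many $N'$. Then $\xi\otimes w$ is nonzero in the colimit of the coinvariants, a contradiction.

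\emph{Step 3.} Let $\langle\cM_N\rangle$ be the spatial realization. Its higher homotopy groups are dual to the cohomology of the indecomposables of $\cM_N$. We claim that
\begin{equation}\label{e-pi}
\colim_N\pi_q(T_N)\otimes\RR\longrightarrow\colim_N\pi_q\langle\cM_N\rangle
\end{equation}
is an isomorphism for $q\ge2$. By lemma~\ref{l-bounded}, the Postnikov tower of $T_N$ has a refinement whose fibers are rationally acyclic, or are Eilenberg--MacLane spaces with rationally trivial monodromy. So Sullivan's theory applies to $T_N$ as it does to a nilpotent space of finite type. Pass to Lie models \cite{Neisendorfer}, and make the resulting ladder commute strictly by cofibrant replacement. Its colimit is a map $\mathfrak t\to\mathfrak m$ of nonnegatively graded differential Lie algebras. By step~2 it is an isomorphism on Chevalley--Eilenberg homology.

In both algebras $H_0$ acts nilpotently on each $H_q$. For $\mathfrak t$ this holds because the bounds in lemma~\ref{l-bounded} do not depend on $N$. For $\mathfrak m$, the duals of the $y_i$ are central. The only other generators of $\cM_N$ in degree one are, in the odd case, the single vertices with two labels from $H''$. They all have the same nonzero weight for the center of $\GL_g$, and by~\eqref{e-weight} only boundedly many weights occur in each degree.

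The usual proof of the Whitehead theorem for nilpotent spaces now applies. The five-term sequences of the lower central series show that $H_0\mathfrak t\cong H_0\mathfrak m$. The first nonzero relative Chevalley--Eilenberg homology group of the connected covers would be a nilpotent module, with zero coinvariants by the Hochschild--Serre spectral sequence. So there is none, and the Whitehead theorem for connected Lie algebras proves the claim.

\emph{Step 4.} The maps $T_{A_N}\to\langle\cM_{A_N}\rangle$ form a strict map of cubes in $A$. By~\eqref{e-pi} and the five lemma, the induced map on $\pi_{k-1}\holim_{A\ne\emptyset}\Omega(-)$ is an isomorphism, after tensoring the source with $\RR$ and passing to the colimit over $N$. By lemma~\ref{l-cube} the source is $\pi_k(X_0)\otimes\RR$. A graph of degree less than $m/3$ has fewer than $m$ hairs, so its labels omit one of the indices $1,\dots,m$. The cube of indecomposables therefore has acyclic total complex in these degrees. Hence the target is $\pi_k\langle\cM_\emptyset\rangle=(H^k(Q_0)\oplus Y^k)^\vee$. This proves the first assertion. The second follows from~\eqref{e-pi} and lemma~\ref{l-dies}.
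\end{proof}

\begin{lem}\label{l-stab}
Let $k\ge2$ and $j=k+2n+1$. The kernel of $\piq_jB\TOP(2n)\to\piq_jB\TOP$ is annihilated by $Y^k$. The image of $\piq_jB\TOP(2n)$ in $\piq_jB\TOP(2n+1)$ maps isomorphically to $\piq_jB\TOP$.
\end{lem}

\begin{proof}
The map $F_0\to F_g$ is injective on homotopy groups. By naturality of~\eqref{e-fib}, an element of $\pi_kX_0^{\mathrm{even}}$ which dies in $X^{\mathrm{even}}_\infty$ therefore stabilizes to zero in $\pi_jB\TOP(2n+1)$. By theorem~\ref{t-disk}, the first map in
\[ \pi_jB\TOP(2n)\otimes\RR\to\pi_jB\TOP(2n+1)\otimes\RR\to\pi_jB\TOP\otimes\RR \]
factors through $(Y^k)^\vee$. This has the same dimension as the last group. The composite is onto by a theorem of Krannich and Kupers \cite{KK}, valid for $2n\ge6$. Both statements follow.
\end{proof}

\begin{proof}[Proof of proposition~\ref{p-count}]
Put $k=j-d-1$. For even $d$ this is theorem~\ref{t-disk}. For $d=2n+1$ let $b_i=\dim\piq_iB\TOP$, and let $\kappa=1$ if $4$ divides $k$ and $\kappa=0$ otherwise. Theorem~\ref{t-disk} and lemma~\ref{l-sink} give
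\[ \dim\piq_kX_0^{\mathrm{odd}}=h^k_{2n+1}+h^k_{2n}+\kappa,\qquad \dim\piq_kX_0^{\mathrm{even}}=h^k_{2n}+b_{j-1}. \]
By lemma~\ref{l-stab}, the connecting homomorphisms of~\eqref{e-fib} leaving degrees $k$ and $k+1$ have ranks $b_{j-1}$ and $b_j$. So $\dim\piq_kF_0=h^k_{2n+1}+\kappa+b_j$, as required.
\end{proof}

\section{Integrals and smoothing theory}\label{s-smooth}
So far the graph classes live on the $(d+1)$-fold loop space of $B\TOP(d)$, where they say nothing about its cohomology ring. We now relate them to the operad. A relation between Kontsevich's integrals and smoothing theory was found, by other means, in \cite{LinXie}. The idea of detecting a graph by attaching a hair is familiar from the algebraic side \cite{TW}.

Let $\TOP(d,d-3)\subset\TOP(d)$ be the subgroup fixing $\RR^{d-3}$ pointwise. An element $\xi\in\pi_{k+d}\TOP(d)$ determines an element of $\pi_kX_0$, through $F_0$ in the odd case.

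\begin{prop}\label{p-local}
Let $k\ge2$. If $\xi$ comes from $\pi_{k+d}\TOP(d,d-3)$, then $\langle I(\gamma),\xi\rangle=0$ for every cocycle $\gamma\in Q_0^k$.
\end{prop}

\begin{proof}
We may assume that $\gamma$ has a single loop order $\ell\ge2$.

\emph{Step 1: a class for $S^2\times\RR^{d-2}$.} Repeat section~\ref{s-int} without handles and with $S^2$ in place of $\RR^2$. Give $S^2$ a metric of very large injectivity radius containing a very large flat disk with center $s_0$. Choose an orthonormal framing of $S^2\times\VV$ which is independent of $z$, is standard over the flat disk, and has the standard last vector. In the definition of $\omega^0$ replace $u'-u$ by $\exp_u^{-1}(u')$ and use the framing at $x$. Extend by zero, and symmetrize in the even case. Properties (a), (b), (c) still hold.

Let $K=S^2\times P$ and $N=K\smallsetminus C\cong S^2\times\RR^{d-2}$. Let $X(N)$ classify bundles supported in $N$, and let $X'$ classify such bundles with a decoration relative to $K$. The group~\eqref{e-obs} now vanishes below degree $2d-4>d$, so $\omega$ is a contractible choice. Since $H^i_c(K)=0$ for $i\le3$, the space of maps $p$ has finite homotopy groups in positive degrees. So $X'\to X(N)$ is an isomorphism on $\piq_i$ for $i\ge2$. The proofs of lemmas~\ref{l-supp} and~\ref{l-stokes} are unchanged.

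For a form $\lambda$ on a decorated bundle put
\[ I(\Gamma;\lambda)=\sum_{x}(\mathrm{val}(x)-2)\int\lambda(x)\wedge\omega_\Gamma, \]
where $x$ runs over the vertices of $\Gamma$ and $\mathrm{val}$ is the valence. When an edge is contracted the numbers $\mathrm{val}(x)-2$ add, and their total is $2\ell-2$. Since $\gamma$ is a cocycle, Stokes' theorem gives
\begin{equation}\label{e-lambda}
dI(\gamma;\lambda)=\pm I(\gamma;d\lambda).
\end{equation}
Let $\nu$ be a $2$-form of integral $1$ on $S^2$. Then $I(\gamma;u^*\nu)$ is a closed form on $X'$. It defines a homomorphism $J\colon\pi_{k+2}X(N)\to\RR$.

\emph{Step 2: evaluation.} By smoothing theory, framed smooth bundles are the same as framed topological bundles. So there is an exact sequence
\[ \pi_{k+2}\mathrm{Homeo}_c(N)\xrightarrow{\,D\,}\pi_{k+2}\map_c(N,\TOP(d))\xrightarrow{\,\mu\,}\pi_{k+2}X(N), \]
where $D$ is the topological derivative. Restriction to $\{s_0\}\times\RR^{d-2}$ gives
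\[ \mathrm{res}\colon\pi_{k+2}\map_c(N,\TOP(d))\longrightarrow\pi_{k+d}\TOP(d). \]
Its kernel consists of the classes supported in a small ball. We claim that, with a fixed sign,
\begin{equation}\label{e-local}
J(\mu\zeta)=\pm(2\ell-2)\,\langle I(\gamma),\mathrm{res}\,\zeta\rangle\quad\text{for all }\zeta .
\end{equation}

Consider a bundle over a base $B$ with a map $s\colon B\to S^2$, such that the fiber over $b$ is supported in a small ball with $u$-coordinate $s(b)$. Triangulate $S^2$ finely, with $s_0$ as a vertex, and let $U_\sigma$ be the neighborhood of radius $1$ of a simplex $\sigma$. By lemma~\ref{l-dec} and induction over the simplices, we can decorate the bundle so that over $s^{-1}(\sigma)$ the decoration is relative to $U_\sigma\times P$. By lemma~\ref{l-supp} the integrands are then supported where every $u$-coordinate is within the injectivity radius of $s$. On that region $u^*\nu-s^*\nu$ is exact. By~\eqref{e-lambda},
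\begin{equation}\label{e-moving}
[I(\gamma;u^*\nu)]=(2\ell-2)\,[s^*\nu]\cup[I(\gamma)]\in H^{k+2}(B;\RR).
\end{equation}
Taking $s$ constant proves~\eqref{e-local} on the kernel of $\mathrm{res}$.

Next represent any $\xi\in\pi_{k+d}\TOP(d)$ by a based map $S^k\to\map_c(\RR^d,\TOP(d))$. Use the framing to implant $\RR^d$ as a small ball about $(s,z_0)\in N$, for each $s\in S^2$. This gives a map
\[ S^2\times S^k\longrightarrow S^2_+\wedge S^k\simeq S^k\vee S^{k+2}\longrightarrow\map_c(N,\TOP(d)). \]
Let $\zeta$ be its restriction to $S^{k+2}$. As $s$ varies, the ball sweeps once across $\{s_0\}\times\RR^{d-2}$, so $\mathrm{res}\,\zeta=\pm\xi$. Use the background decoration over $S^2\times *$. Then $J(\mu\zeta)$ is the value of~\eqref{e-moving} on the fundamental class of $S^2\times S^k$. Over $\{s_0\}\times S^k$ the integrands are supported over the flat disk, so $I(\gamma)$ is there the form of section~\ref{s-int}. This proves~\eqref{e-local} for these $\zeta$, and hence for all $\zeta$.

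\emph{Step 3.} By~\eqref{e-local} and exactness, it remains to show that the given $\xi$ is in the image of $\mathrm{res}\circ D$. Identify $N$ with $\RR^d\smallsetminus\RR^{d-3}$, so that $\{s_0\}\times\RR^{d-2}$ becomes an open half-space bounded by $\RR^{d-3}$. On this contractible set we may use the standard framing. The group of compactly supported homeomorphisms of $\RR^d$ fixing $\RR^{d-3}$ pointwise is contractible by the Alexander trick. Passing to germs along $\RR^{d-3}$ is a fibration with fiber $\mathrm{Homeo}_c(N)$. The derivative identifies the space of germs with $\Omega^{d-3}\TOP(d,d-3)$; compare \cite{Lashof}. Indeed the germs form a flexible sheaf on $\RR^{d-3}$, by relative isotopy extension \cite{EK}, with stalks equivalent to $\TOP(d,d-3)$. Therefore
\[ \mathrm{Homeo}_c(N)\simeq\Omega^{d-2}\TOP(d,d-3). \]
The derivative along the closed half-space maps this fibration to the path fibration of $\Omega^{d-3}\TOP(d)$. So $\mathrm{res}\circ D$ is, up to sign, induced by the inclusion $\TOP(d,d-3)\to\TOP(d)$.
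\end{proof}

\begin{proof}[Proof of proposition~\ref{p-detect}]
Put $k=j-d-1$ and let $\xi\in\pi_{k+d}\TOP(d)$ have rationally trivial image. Consider
\[ \TOP(d)/\TOP(d,d-3)\longrightarrow\map^h(\mathsf E_{d-3},\mathsf E_d)\longrightarrow\map^h(\mathsf E_{d-3},\mathsf E_d^\QQ), \]
where $\map^h$ denotes derived maps of operads. Since the codimension is three, the first map is an equivalence after taking $(d-2)$-fold loops, by Boavida de Brito and Weiss \cite{BW}; see also \cite{KKfound}. For the same reason the second is a rational isomorphism on higher homotopy groups \cite{FTW}. The composite from $\TOP(d)$ factors through the automorphisms of $\mathsf E_d^\QQ$. So a nonzero multiple of $\xi$ comes from $\TOP(d,d-3)$. By proposition~\ref{p-local}, all of $H^k(Q_0)$ annihilates $\xi$.

If $d$ is even, $Y^k$ annihilates $\xi$ by lemma~\ref{l-stab}. So $\xi$ is rationally zero by theorem~\ref{t-disk}.

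Let $d=2n+1$. The Borel classes of the alternating sum of the fiberwise homology groups vanish for every smooth bundle with compact fibers \cite{DWW}. Hence, for every $q$, the $x_i$ have primitives on the colimit over $g$ of the classifying spaces for diffeomorphisms of $V_g\times[0,1]^q$ fixing $D^{2n}\times[0,1]^q$. These pull back to the $y_i$, up to exact forms. Restricting to $g=0$, we see that the classes $y_i$ on $X_0$ come from the classifying space for concordances of $D^{2n}\times[0,1]^q$. So they annihilate every element which dies in the stable concordance space. By smoothing theory \cite{Waldhausen}, the image of $\xi$ there is obtained from its image under
\[ \pi_j\Bt(\RR^d)\to\pi_{j-1}\big(\TOP(d)/\TOP(d-1)\big)\to\pi_{j-d}\,\Theta\Bt^{(1)}, \]
where $\Theta\Bt^{(1)}$ is the first derivative spectrum. This homomorphism factors through $\pi_jT_1\Bt(\RR^d)$, since $\Bt$ and $T_1\Bt$ have the same first derivative. So $Y^k$ annihilates $\xi$.

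By theorem~\ref{t-disk}, $\xi$ is zero in $\piq_kX_0^{\mathrm{odd}}$. By~\eqref{e-fib} it comes from $\piq_jB\TOP(2n)$. As it vanishes in $\piq_jB\TOP$, it is rationally zero by lemma~\ref{l-stab}.
\end{proof}

This completes the proof of theorem~A.

\section{Inverting the Euler class}\label{s-euler}
\begin{proof}[Proof of corollary B]
We saw in section~\ref{s-easy} that the generator of the Chevalley--Eilenberg algebra $C^*(\fg_d)$ dual to $L$ is a nonzero multiple of $e$. Write $\fg_d=\QQ L\ltimes\fg'$. The operator $\nabla=[L,-]$ adds an edge in all ways. Divide each generator of loop order $\ell\ge2$ by the $\ell$-th power of the generator dual to $L$. This gives
\[ C^*(\fg_d)[e^{-1}]\cong\QQ[e^{\pm1}]\otimes C^*(\fg'_\nabla), \]
where in $\fg'_\nabla$ a graph with $E$ edges has degree $-E$, and $\nabla$ is added to the differential.

Let $\mathfrak f$ be the Lie algebra of all connected graphs without tadpoles and of positive loop order, with this grading and this differential. It is acyclic by a theorem of Khoroshkin, Willwacher and \v Zivkovi\'c \cite{KWZ}; the omitted trees form an acyclic quotient complex. Let $\mathfrak f_{\ge2}$ be the ideal of loop order at least two. The inclusion $\fg'_\nabla\to\mathfrak f_{\ge2}$ is a quasi-isomorphism, by \cite[Prop.~3.4]{Willwacher} and the filtration by loop order, which is finite in each degree. The quotient $\mathfrak f/\mathfrak f_{\ge2}$ is abelian, and its homology is spanned by the polygons with $4i+1$ edges, $i\ge1$.

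Thus $\fg'_\nabla$ is equivalent to the homotopy fiber of $0\to\mathfrak f/\mathfrak f_{\ge2}$. This is an abelian Lie algebra with one homology class in each degree $-(4i+2)$. Its Chevalley--Eilenberg cohomology is an exterior algebra on classes of degrees $-(4i+1)$. Now apply theorem~A.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bjorner} A. Bj\"orner, \emph{The homology and shellability of matroids and geometric lattices}, in: Matroid applications, Cambridge Univ. Press, 1992.
\bibitem{BW} P. Boavida de Brito, M. Weiss, \emph{Spaces of smooth embeddings and configuration categories}, J. Topol. 11 (2018).
\bibitem{Borel} A. Borel, \emph{Stable real cohomology of arithmetic groups}, Ann. Sci. \'Ecole Norm. Sup. 7 (1974); part II in: Manifolds and Lie groups, Birkh\"auser, 1981.
\bibitem{BP} B. Botvinnik, N. Perlmutter, \emph{Stable moduli spaces of high-dimensional handlebodies}, J. Topol. 10 (2017).
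\bibitem{BotWat} B. Botvinnik, T. Watanabe, \emph{Brunnian links and Kontsevich graph complex I}, arXiv:2601.08200.
\bibitem{Brown} F. Brown, \emph{Mixed Tate motives over $\ZZ$}, Ann. of Math. 175 (2012).
\bibitem{CW} R. Campos, T. Willwacher, \emph{A model for configuration spaces of points}, Algebr. Geom. Topol. 23 (2023).
\bibitem{DWW} W. Dwyer, M. Weiss, B. Williams, \emph{A parametrized index theorem for the algebraic $K$-theory Euler class}, Acta Math. 190 (2003).
\bibitem{EK} R. Edwards, R. Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. 93 (1971).
\bibitem{FNW} M. Felder, F. Naef, T. Willwacher, \emph{Stable cohomology of graph complexes}, Selecta Math. 29 (2023).
\bibitem{FTW} B. Fresse, V. Turchin, T. Willwacher, \emph{The rational homotopy of mapping spaces of $E_n$ operads}, arXiv:1703.06123.
\bibitem{FW} B. Fresse, T. Willwacher, \emph{Mapping spaces for dg Hopf cooperads and homotopy automorphisms of the rationalization of $E_n$-operads}, arXiv:2003.02939.
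\bibitem{GRW1} S. Galatius, O. Randal-Williams, \emph{Stable moduli spaces of high-dimensional manifolds}, Acta Math. 212 (2014).
\bibitem{GRW2} S. Galatius, O. Randal-Williams, \emph{Homological stability for moduli spaces of high dimensional manifolds II}, Ann. of Math. 186 (2017).
\bibitem{GRWind} S. Galatius, O. Randal-Williams, \emph{Algebraic independence of topological Pontryagin classes}, arXiv:2208.11507.
\bibitem{GK} T. Goodwillie, J. Klein, \emph{Multiple disjunction for spaces of smooth embeddings}, J. Topol. 8 (2015).
\bibitem{GW} T. Goodwillie, M. Weiss, \emph{Embeddings from the point of view of immersion theory II}, Geom. Topol. 3 (1999).
\bibitem{KWZ} A. Khoroshkin, T. Willwacher, M. \v Zivkovi\'c, \emph{Differentials on graph complexes}, Adv. Math. 307 (2017).
\bibitem{KS} R. Kirby, L. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Princeton, 1977.
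\bibitem{Kontsevich} M. Kontsevich, \emph{Feynman diagrams and low-dimensional topology}, First European Congress of Mathematics II, 1994.
\bibitem{Krannich} M. Krannich, \emph{A homological approach to pseudoisotopy theory I}, Invent. Math. 227 (2022).
\bibitem{KKfound} M. Krannich, A. Kupers, \emph{$\infty$-operadic foundations for embedding calculus}, preprint, 2024.
\bibitem{KK} M. Krannich, A. Kupers, \emph{Pontryagin--Weiss classes and a rational decomposition of spaces of homeomorphisms}, arXiv:2504.20265.
\bibitem{KrRW} M. Krannich, O. Randal-Williams, \emph{Diffeomorphisms of discs and the second Weiss derivative of $B\mathrm{Top}(-)$}, arXiv:2109.03500.
\bibitem{Kreck} M. Kreck, \emph{Isotopy classes of diffeomorphisms of $(k-1)$-connected almost-parallelizable $2k$-manifolds}, Lecture Notes in Math. 763, 1979.
\bibitem{Kupers} A. Kupers, \emph{Some finiteness results for groups of automorphisms of manifolds}, Geom. Topol. 23 (2019).
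\bibitem{KRWtor} A. Kupers, O. Randal-Williams, \emph{On the cohomology of Torelli groups}, Forum Math. Pi 8 (2020).
\bibitem{KRWalg} A. Kupers, O. Randal-Williams, \emph{The cohomology of Torelli groups is algebraic}, Forum Math. Sigma 8 (2020).
\bibitem{KRWdisc} A. Kupers, O. Randal-Williams, \emph{On diffeomorphisms of even-dimensional discs}, arXiv:2007.13884.
\bibitem{LV} P. Lambrechts, I. Voli\'c, \emph{Formality of the little $N$-disks operad}, Mem. Amer. Math. Soc. 230 (2014).
\bibitem{Lashof} R. Lashof, \emph{Embedding spaces}, Illinois J. Math. 20 (1976).
\bibitem{LinXie} J. Lin, Y. Xie, \emph{Configuration space integrals and formal smooth structures}, preprint, 2023.
\bibitem{LF} J. Lobo Fernandes, \emph{Stable moduli spaces of odd-dimensional manifold triads}, arXiv:2510.17986.
\bibitem{Neisendorfer} J. Neisendorfer, \emph{Lie algebras, coalgebras and rational homotopy theory for nilpotent spaces}, Pacific J. Math. 74 (1978).
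\bibitem{Prigge} N. Prigge, \emph{Characteristic classes of framed fibre bundles}, arXiv:2505.04428.
\bibitem{ICM} O. Randal-Williams, \emph{Diffeomorphisms of discs}, Proc. ICM 2022.
\bibitem{ReisWeiss} R. Reis, M. Weiss, \emph{Rational Pontryagin classes and functor calculus}, arXiv:1102.0233.
\bibitem{Sullivan} D. Sullivan, \emph{La classe d'Euler r\'eelle d'un fibr\'e vectoriel \`a groupe structural $SL_n(\ZZ)$ est nulle}, C. R. Acad. Sci. Paris 281 (1975).
\bibitem{TW} V. Turchin, T. Willwacher, \emph{Commutative hairy graphs and representations of $\mathrm{Out}(F_r)$}, J. Topol. 10 (2017).
\bibitem{Waldhausen} F. Waldhausen, \emph{Algebraic $K$-theory of spaces, a manifold approach}, CMS Conf. Proc. 2, 1982.
\bibitem{Wall} C. T. C. Wall, \emph{Classification problems in differential topology II}, Topology 2 (1963).
\bibitem{Watanabe} T. Watanabe, \emph{On Kontsevich's characteristic classes for higher-dimensional sphere bundles II}, J. Topol. 2 (2009).
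\bibitem{Dalian} M. Weiss, \emph{Dalian notes on rational Pontryagin classes}, arXiv:1507.00153.
\bibitem{Willwacher} T. Willwacher, \emph{M. Kontsevich's graph complex and the Grothendieck--Teichm\"uller Lie algebra}, Invent. Math. 200 (2015).
\bibitem{Zivkovic} M. \v Zivkovi\'c, \emph{Multi-directed graph complexes and quasi-isomorphisms between them II: sourced graphs}, arXiv:1712.01203.
\end{thebibliography}
\end{document}
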